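\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ffi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\nr}{\mathrm{nr}}

\title[The failure of purity for Witt groups]{Hermitian $K$-theory of quadrics and the failure of purity for Witt groups}
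\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an unramified quadratic form over the function field of a smooth
variety need not be Witt equivalent to the generic fibre of a quadratic bundle.
We give affine and projective counter-examples of dimension $5$; purity is known
to hold in all smaller dimensions. Over the complex numbers we give affine and
projective counter-examples of dimension $8$. In arbitrarily large dimension, a
Witt class may extend to the complement of a single point without extending to the
whole variety. As an application, the image of the Witt group of a smooth projective
variety in that of its function field is not a birational invariant.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A theorem of Ojanguren and Panin \cite{OP} says that Witt groups satisfy purity
locally on a smooth variety: a quadratic form over the function field which extends
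over all points of codimension one extends to a neighbourhood of any given point.
The purity problem asks for the global statement. Let $X$ be a smooth variety over a
field $k$ of characteristic $\neq 2$, and let $W_{\nr}(X)\subset W(k(X))$ be the group
of classes which come from $W(O_{X,x})$ for every point $x$ of codimension one.
We say that \emph{purity holds for $X$} if the map
\[
W(X)\longrightarrow W_{\nr}(X)
\]
is surjective.

The problem goes back to Colliot-Th\'el\`ene and Sansuc, who proved purity in
dimension $\leq 2$ \cite{CS}. It was proved in dimension $3$ by Ojanguren, Parimala,
Sridharan and Suresh \cite{OPSS}, and in dimension $4$ by Balmer and Walter
\cite{BW}; see \cite{Auel} for a survey. Totaro showed that the map need not be
injective \cite{Totaro}. Antieau and Williams showed that the analog of purity
fails for $PGL_p$-torsors \cite{AW}. To our knowledge, surjectivity for Witt groups
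has remained undecided in every dimension $\geq 5$.

We show that it fails from dimension $5$ on. Let $q$ be an anisotropic Albert form,
that is, an anisotropic form of rank $6$ and determinant $-1$. One such form is
\[
q=x_0^2+x_1^2+x_2^2+2x_3^2+sx_4^2-2sx_5^2\qquad\text{over }\Q(s).
\]
By Theorem \ref{thm:main}, purity fails for the smooth affine variety
\[
X=\pp^5-\{q=0\}.
\]
The same theorem gives, for every $m\geq1$, a variety of dimension $4m+1$ and a
quadratic bundle on the complement of one point whose generic Witt class does not
extend to the whole variety. So purity cannot be rescued by assuming that the class
extends outside a subset of large codimension. We deduce counter-examples over every
field of characteristic $\neq2$ (Corollary \ref{cor:anyfield}), smooth projective
counter-examples of dimension $5$, and smooth projective complex ones of dimension
$8$ (Theorem \ref{thm:projective}). Finally, although $W_{\nr}(X)$ is a birational
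invariant of smooth projective varieties, the image of $W(X)$ in it is not
(Corollary \ref{cor:birational}). Dimension $5$ is optimal when the ground field is
allowed to vary. We do not determine the smallest dimension of a complex
counter-example; it lies between $5$ and $8$.

We quote our general tools from Schlichting's work on hermitian $K$-theory and derived
equivalences \cite{Sch}. There, the hermitian $K$-theory of a derived category with
duality is assembled from its $K$-theory and its Witt groups. We use these tools, at the level of $K_0$ and Witt groups, in two ways.
First, two pieces of a derived category which are interchanged by the duality
contribute $K$-theory only, and so they are invisible to Witt groups. We apply this
to the two families of spinor bundles on a quadric and find that the complement of
the quadric has very few Witt classes. Second, the Bott sequence attaches to a Witt
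class a $K$-theory class, well defined up to hyperbolic ones. On an Albert quadric
this gives an Euler characteristic modulo $2$. It is odd on a certain bundle of rank
$3$ although all closed points have even degree.

Several ingredients are due to other authors. For Witt groups, the localization
sequence is Balmer's \cite{Balmer}, and the use of exceptional collections is
Walter's \cite{Walter}. Computations closely related to Section \ref{sec:complement}
were made by Xie in his study of the Witt groups of quadrics \cite{Xie}. That Albert
quadrics carry non-constant unramified classes is known from the work of Kahn, Rost
and Sujatha \cite{KRS}. The comparison of Euler characteristics with degrees of
points is the subject of \cite{ELW}. Our passage to projective varieties combines
Kawamata's covering trick \cite{Kawamata} with a degeneration in the style of Gabber's
appendix to \cite{CT}.
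\vspace{1ex}

The article is organized as follows. Section \ref{sec:tools} states the results from
hermitian $K$-theory that we need and contains two preliminary lemmas.
In Section \ref{sec:complement} we show that the residue along a quadric of a Witt
class on its complement is constant, whereas any residue can be realized once a point
is removed. In Section \ref{sec:nonconstant} we construct non-constant classes on
quadrics and obtain the affine counter-examples. Section \ref{sec:projective} treats
projective varieties.
\vspace{1ex}

{\bf Conventions.}
All fields have characteristic $\neq2$. Varieties are quasi-projective and
geometrically integral. We write $D^b(Y)$ for the bounded derived category of vector
bundles on $Y$, with its usual duality $\vee$. For $a\in W(Y)$ we write
$a_\eta\in W(k(Y))$ for its generic class. A class is \emph{constant} if it comes from
$W(k)$. For Springer's theorems on extensions of odd degree and on discretely valued
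fields we refer to \cite{Lam}.

\section{Witt groups, $K$-theory and supports}
\label{sec:tools}

\subsection{Results from hermitian $K$-theory}
Let $\T$ be the triangulated category of a $k$-linear dg category with weak
equivalences and duality. Thick subcategories stable under the duality, and the
quotients by them, are again of this form. The Witt groups $W^i(\T)$ are $4$-periodic
in $i$. They are the negative homotopy groups of the Grothendieck-Witt spectra of
$\T$ \cite[Proposition 6.3]{Sch}. Hence the theorems of \cite{Sch} give the following.

\begin{itemize}
\item[(B)] \emph{Bott sequence} \cite[Theorem 6.1]{Sch}. The group $W^0(\T)$ is the
cokernel of the hyperbolic map $H:K_0(\T)\to GW_0(\T)$. The forgetful map
$F:GW_0(\T)\to K_0(\T)$ satisfies $FH(x)=x+x^{\vee}$.
\item[(I)] \emph{Invariance} \cite[Theorem 6.5]{Sch}. A form functor which is an
equivalence of triangulated categories induces isomorphisms of Witt groups.
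\item[(L)] \emph{Localization} \cite[Theorem 6.6]{Sch}. For a thick subcategory
$\T_0\subset\T$ stable under the duality there is a natural long exact sequence
\[
\cdots\to W^i(\T_0)\to W^i(\T)\to W^i(\T/\T_0)\to W^{i+1}(\T_0)\to\cdots.
\]
\item[(A)] \emph{Additivity} \cite[Proposition 6.8]{Sch}. Suppose that $\T$ is generated
by $\A$ and $\A^\vee$ for a triangulated subcategory $\A$ with $\Hom(\A,\A^\vee)=0$.
Then the Grothendieck-Witt theory of $\T$ is the $K$-theory of $\A$, and $W^i(\T)=0$
for all $i$.
\end{itemize}

Let $Y$ be a regular noetherian separated $k$-scheme of finite dimension. Then
$W^0(D^b(Y))$ is the usual Witt group $W(Y)$. For a closed subset $Z\subset Y$ let
$W^i_Z(Y)$ denote the Witt groups of complexes supported on $Z$. By (L) they fit into
the usual long exact sequences with supports. We need two more facts.

\begin{itemize}
\item[(D)] \emph{D\'evissage} \cite{Gille07}, \cite[Theorem 9.19]{Sch}. If $Z\subset Y$
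is regular of pure codimension $c$ with normal bundle $N_Z$, then direct image gives
isomorphisms $W^{i}(Z,\det N_Z)\cong W^{i+c}_Z(Y)$.
\item[(H)] \emph{Homotopy invariance} \cite{Gille03}. The total space of a vector bundle
over $Y$ has the same Witt groups as $Y$.
\end{itemize}

For a point $y\in Y$ of codimension $p$, it follows that
\begin{equation}
\label{eqn:local}
W^i_y(\Spec O_{Y,y})\cong W^{i-p}(k(y)),
\end{equation}
and this group vanishes unless $i\equiv p \bmod 4$. When $p=1$, the boundary map from
the Witt group of the fraction field to $W^1_y(\Spec O_{Y,y})\cong W(k(y))$ is, up to
sign, the second residue map \cite{BW}.

\subsection{Supports of large codimension}
Parts (1) and (2) of the next lemma are contained in \cite{BW}.

\begin{lemma}
\label{lem:support}
Let $Y$ be a smooth variety.
\begin{enumerate}
\item If $a\in W(Y)$ and $a_\eta=0$, then $a$ comes from $W^0_Z(Y)$ for a closed subset
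$Z$ of codimension $\geq4$.
\item Every class in $W_{\nr}(Y)$ comes from $W(Y-Z)$ for a closed subset $Z$ of
codimension $\geq5$.
\item If $a\in W(Y)$ and $a_\eta=0$, then $a$ restricts to zero at every point of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b\in W^i_Z(Y)$ where $Z$ has codimension $\geq p$. Suppose that $b$ vanishes in
the group (\ref{eqn:local}) for each of the finitely many points $y\in Z$ of codimension
$p$ in $Y$. Then $b$ vanishes on an open subset $V$ containing these points. By (L) it
comes from $W^i_{Z-V}(Y)$, and $Z-V$ has codimension $\geq p+1$. The hypothesis is
automatic when $p\not\equiv i \bmod 4$.

For (1), apply this with $i=0$ and $p=0,1,2,3$. For (2), choose $\psi\in W(Y-Z_1)$ with
the given generic class, and let $b\in W^1_{Z_1}(Y)$ be its boundary. The class $b$
vanishes at the points of codimension one because $\psi_\eta$ is unramified. Taking
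$p=1,2,3,4$, we see that $b$ comes from $W^1_Z(Y)$ for some $Z\subset Z_1$ of
codimension $\geq 5$. Then $\psi$ extends to $Y-Z$.

For (3), let $f_1,\dots,f_p$ be regular parameters of the local ring $R$ of the point.
A unimodular form over a discrete valuation ring which is Witt trivial over the fraction
field is Witt trivial over the residue field. Apply this successively to the
localizations of $R/(f_1,\dots,f_{j-1})$ at the prime $(f_j)$.
\end{proof}

\subsection{Symmetric collections of line bundles}

\begin{lemma}
\label{lem:symmetric}
Let $Y$ be a smooth projective variety with a line bundle $O(1)$. Assume that
$H^*(Y,O)=k$ and $H^*(Y,O(-j))=0$ for $1\leq j\leq 2r$. Let $\cL_r\subset D^b(Y)$ be the
triangulated subcategory generated by the $O(j)$ with $|j|\leq r$. Then
$W^i(k)\to W^i(\cL_r)$ is an isomorphism for all $i$.
\end{lemma}

\begin{proof}
The categories $\cL_0\simeq D^b(k)$ and $\cL_r$ are generated by exceptional collections,
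so they are thick. Let $\A\subset\cL_r/\cL_0$ be generated by $O(1),\dots,O(r)$. Then
$\A$ and $\A^\vee$ generate the quotient. For $1\leq j\leq r$ the bundle $O(-j)$ is right
orthogonal to $\cL_0$, so morphisms into it are the same in $\cL_r$ and in
$\cL_r/\cL_0$. Therefore $\Hom(\A,\A^\vee)=0$, and the lemma follows from (A) and (L).
\end{proof}

In particular, Beilinson's exceptional collection gives
\begin{equation}
\label{eqn:evenP}
W^1(\pp^{2r})=W^1(k)=0.
\end{equation}

\section{The complement of a quadric}
\label{sec:complement}

In this section and the next, $m\geq1$ is an integer and $n=4m$. We fix a
non-degenerate quadratic space $(V,q)$ over $k$ with
\[
\dim V=n+2,\qquad \det q=-1\in k^\times/k^{\times2}.
\]
Thus the signed discriminant of $q$ is trivial. Let $P\cong\pp^{n+1}$ be the space of
lines in $V$, let $i:Q\subset P$ be the quadric $q=0$, and put $X=P-Q$. Since
$\omega_Q=O(-4m)$, we have
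\begin{equation}
\label{eqn:cohQ}
H^*(Q,O)=k,\qquad H^*(Q,O(-j))=0\quad\text{for }0<j<4m.
\end{equation}

\subsection{Spinor bundles}
Let $C=C_0\oplus C_1$ be the Clifford algebra of $q$. By our assumption on the
determinant, a suitable scalar multiple $z$ of the product of an orthogonal basis
satisfies $z^2=1$. The element $z$ is central in $C_0$. Let $M=M_0\oplus M_1$ be a finite
dimensional $\Z/2$-graded $C$-module. We say that $M$ has \emph{type $\pm$} if $z$ acts
on $M_0$ as $\pm1$. Clifford multiplication with the tautological vector defines an
exact complex on $Q$
\[
\cdots\to M_1\otimes O(-1)\to M_0\otimes O\to M_1\otimes O(1)\to M_0\otimes O(2)\to\cdots.
\]
Let $S(M)$ be the kernel of $M_0\otimes O\to M_1\otimes O(1)$. Let
$\cS_\pm\subset D^b(Q)$ be the triangulated subcategory generated by the bundles $S(M)$
with $M$ of type $\pm$.

We use Kapranov's description of $D^b(Q)$ \cite{Kapranov}; see \cite{Kuznetsov}, and
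\cite[Theorem 2.2.1]{ABB} for arbitrary ground fields. It says that there are no
non-zero morphisms between $\cS_+$ and $\cS_-$ in either direction, and that there is a
semi-orthogonal decomposition
\begin{equation}
\label{eqn:SOD}
D^b(Q)=\langle\,O(1-2m),\dots,O(-1),\ \cS_+,\ \cS_-,\ O,\dots,O(2m)\,\rangle .
\end{equation}
The references place the $n$ line bundles differently; one passes to (\ref{eqn:SOD})
by applying the Serre functor to some of them.

Let $\K\subset D^b(Q)$ be the kernel of the functor $B\mapsto R\Gamma(Q,B(-2m))$. It is
the right orthogonal of $O(2m)$, so it is generated by the other terms of
(\ref{eqn:SOD}). By Serre duality, it is stable under $\vee$.

\begin{proposition}
\label{prop:K}
The map $W^i(k)\to W^i(\K)$ is an isomorphism for all $i$.
\end{proposition}

\begin{proof}
By (\ref{eqn:cohQ}), Lemma \ref{lem:symmetric} applies to $\cL=\cL_{2m-1}\subset\K$. In
view of (L), it suffices to show that the Witt groups of $\K/\cL$ vanish. By
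(\ref{eqn:SOD}), the quotient functor restricts to an equivalence
$\cS_+\times\cS_-\simeq\K/\cL$. We claim that the duality on $\K/\cL$ interchanges the
two factors.

Make $M^\vee$ into a graded $C$-module by $(vf)(x)=f(vx)$ for $v\in V$. The complex
attached to $M^\vee$ is the dual of the complex attached to $M$. Hence there is an exact
sequence
\[
0\to S(M^\vee)\to M_0^\vee\otimes O\to S(M)^\vee\to0,
\]
and $S(M)^\vee\cong S(M^\vee)[1]$ in $\K/\cL$. Reversing the order of a product of
$4m+2$ orthogonal vectors multiplies it by $(-1)^{(2m+1)(4m+1)}=-1$. So $M$ and $M^\vee$
have opposite types, which proves the claim. Now apply (A) with $\A=\cS_+$.
\end{proof}

\subsection{Residues along the quadric}
The normal bundle of $Q$ in $P$ is $O(2)$. By (D), the functor $B\mapsto i_*B(1)$ gives an
isomorphism $W(Q)\cong W^1_Q(P)$. Choose a rational point $o\in X(k)$. By excision we
obtain a residue map
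\[
\partial:W(X-o)\longrightarrow W^1_Q(P-o)=W^1_Q(P)\cong W(Q).
\]
We also write $\partial$ for its composition with the restriction $W(X)\to W(X-o)$.

\begin{theorem}
\label{thm:residues}
\phantom{1}
\begin{enumerate}
\item The map $\partial:W(X-o)\to W(Q)$ is surjective.
\item For every $\psi\in W(X)$, the class $\partial\psi\in W(Q)$ is constant.
\end{enumerate}
\end{theorem}

\begin{proof}
Projection from $o$ exhibits $P-o$ as a line bundle over $\pp^{4m}$. By (H) and
(\ref{eqn:evenP}) we have $W^1(P-o)=0$. So (1) follows from the localization sequence
for $Q\subset P-o$.

For (2), let $\K_P\subset D^b(P)$ be the kernel of $B\mapsto R\Gamma(P,B(-2m-1))$. It is
stable under $\vee$ because $\omega_P=O(-4m-2)$. The bundles $O_Q(2m)$ and $O_P(2m+1)$ are
exceptional. Hence the functors defining $\K$ and $\K_P$ induce equivalences of
$D^b(Q)/\K$ and $D^b(P)/\K_P$ with $D^b(k)$. Since
\[
R\Gamma\bigl(P,(i_*B(1))(-2m-1)\bigr)=R\Gamma(Q,B(-2m)),
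\]
the form functor $B\mapsto i_*B(1)$ sends $\K$ into $\K_P$ and induces an equivalence of
the quotients. By (I) we obtain a commutative square
\[
\begin{array}{ccc}
W^0(Q)&\longrightarrow&W^0(D^b(Q)/\K)\\[1ex]
\big\downarrow&&\big\downarrow{\scriptstyle\cong}\\[1ex]
W^1(P)&\longrightarrow&W^1(D^b(P)/\K_P).
\end{array}
\]
If $\psi\in W(X)$, then $\partial\psi$ maps to zero in $W^1(P)$. Therefore it maps to zero
in $W^0(D^b(Q)/\K)$. By (L) it comes from $W^0(\K)$, and $W^0(\K)=W(k)$ by
Proposition \ref{prop:K}.
\end{proof}

\begin{corollary}
\label{cor:criterion}
Suppose that there is a class $a\in W(Q)$ such that $a_\eta\in W(k(Q))$ is not constant.
Then there is a class $\psi\in W(X-o)$ such that $\psi_\eta$ lies in $W_{\nr}(X)$ but not
in the image of $W(X)$.
\end{corollary}

\begin{proof}
Choose $\psi\in W(X-o)$ with $\partial\psi=a$. The class $\psi_\eta$ is unramified on $X$
because $o$ has codimension $>1$. The residue map commutes with localization at the
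generic point of $Q$, so $(\partial\psi)_\eta$ depends only on $\psi_\eta$. If
$\psi_\eta=\psi'_\eta$ with $\psi'\in W(X)$, then $a_\eta=(\partial\psi')_\eta$. This is
constant by Theorem \ref{thm:residues} (2), contrary to the hypothesis.
\end{proof}

\section{Non-constant classes on quadrics}
\label{sec:nonconstant}

\subsection{The bundle of self-dual forms}
Let $b$ be the bilinear form with $b(v,v)=q(v)$, and let
$\ell=O(-1)\subset V\otimes O_Q$ be the tautological isotropic line. Then
\[
N=\ell^\perp/\ell
\]
is an orthogonal bundle of rank $n$ on $Q$. The filtration
$\ell\subset\ell^\perp\subset V\otimes O_Q$ gives a canonical isomorphism
$\Lambda^nN\cong\Lambda^{n+2}V\otimes O_Q$. Under this isomorphism the form on
$\Lambda^nN$ corresponds to $-\det b$. As $\det q=-1$, we can choose
$\delta\in\Lambda^{n+2}V$ which has length $1$ as a section of $\Lambda^nN$.

Define the star operator on $\Lambda^{2m}N$ by
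$\alpha\wedge{*\beta}=b(\alpha,\beta)\,\delta$. Since $2m$ is even, it is an isometry with
$*^2=1$. Its eigenbundles for $+1$ and $-1$ give an orthogonal decomposition
\[
\Lambda^{2m}N=E\perp E'.
\]
We will show in two situations that the class $[E]\in W(Q)$ satisfies the hypothesis of
Corollary \ref{cor:criterion}.

\subsection{Albert quadrics}

\begin{proposition}
\label{prop:Albert}
If $m=1$ and $q$ is anisotropic, then $[E]_\eta$ is not constant.
\end{proposition}

\begin{proof}
Here $Q$ has dimension $4$ and $\omega_Q=O(-4)$. Consider the homomorphism
\[
\lambda:K_0(Q)\to\Z:\quad x\mapsto\chi(Q,x(-2)).
\]
Serre duality gives $\lambda(x^\vee)=\lambda(x)$. By (B), the map $\lambda\circ F$
takes even values on hyperbolic classes and induces a homomorphism
\[
\eps:W(Q)\to\Z/2.
\]
We verify three properties of $\eps$.

First, $\eps$ vanishes on constant classes because $\chi(Q,O(-2))=0$.

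Second, $\eps(a)=0$ whenever $a_\eta=0$. By Lemma \ref{lem:support} (1), such a class is
represented by a symmetric complex supported on finitely many closed points. Its Euler
characteristic is an integral combination of the degrees of these points. All these
degrees are even, since $q$ stays anisotropic over extensions of odd degree.

Third, $\eps[E]=1$. Let $L$ be the class of $O(1)$ in $K_0(Q)$. From
$[N]=6-L-L^{-1}$ we get
\[
[\Lambda^2N]=16-6(L+L^{-1})+L^2+L^{-2}.
\]
We have $\chi(O)=\chi(O(-4))=1$ and $\chi(O(-j))=0$ for $j=1,2,3$. Hence
$\lambda[\Lambda^2N]=2$. A reflection of $(V,q)$ induces an automorphism of $Q$ which
preserves $O(1)$ and $N$ and sends $\delta$ to $-\delta$. It therefore interchanges $E$
and $E'$. So $\lambda[E]=\lambda[E']=1$.

If $[E]_\eta=c_\eta$ for a constant class $c$, the first two properties would give
$\eps[E]=\eps(c)=0$. This contradicts the third.
\end{proof}

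\subsection{Generic quadrics}
In higher dimensions a generically trivial class may have support of positive
dimension, and we argue differently. We restrict to monomial forms, as in the study of
Witt invariants in \cite{GMS}.

\begin{proposition}
\label{prop:generic}
Let $k_0$ be a field, let $k=k_0(t_1,\dots,t_{n+1})$, and put $t_{n+2}=-t_1\cdots t_{n+1}$.
For $q=\langle t_1,\dots,t_{n+2}\rangle$, the class $[E]_\eta$ is not constant.
\end{proposition}

\begin{proof}
The construction of $E$ commutes with field extensions, and a constant class stays
constant. So we may replace $k$ with $\bar k_0((t_1))\cdots((t_{n+1}))$. By Springer's
theorem, $W(k)$ is then the group ring $\ff_2[k^\times/k^{\times2}]$. The same description
holds for every quadratic extension of $k$. For $I\subset\{1,\dots,n+2\}$ put
$t_I=\prod_{l\in I}t_l$. Every square class of $k$ is that of some $t_I$. Two subsets give
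the same square class if and only if they are equal or complementary.

Suppose that $[E]_\eta$ comes from $c\in W(k)$. Let $c(I)\in\ff_2$ be the coefficient of
$\langle t_I\rangle$ in $c$. Then $c(I)=c(I^c)$.

Fix $i\neq j$ and let $R$ be the set of the remaining $n$ indices. Let $e_l$ be the
standard basis of $V$. The line spanned by $e_i$ and $e_j$ meets $Q$ in a closed point $x$
with residue field $k'=k(\sqrt{t_it_j})$. The fibre $N_x$ has the orthogonal basis $e_l$,
$l\in R$. For $J\subset R$ with $|J|=2m$, the vector $e_J=\bigwedge_{l\in J}e_l$ has length
$t_J$, and $*e_J$ is a multiple of $e_{R-J}$. Choosing one $J$ from each pair $\{J,R-J\}$,
we obtain an orthogonal basis $e_J+*e_J$ of $E_x$ with lengths $2t_J$. Since $2$ is a
square in $k$, Lemma \ref{lem:support} (3) gives
\begin{equation}
\label{eqn:fibre}
c_{k'}=[E_x]=\sum_{\{J,R-J\},\ |J|=2m}\langle t_J\rangle\quad\in W(k').
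\end{equation}
The kernel of $k^\times/k^{\times2}\to k'^{\times}/k'^{\times2}$ is generated by $t_it_j$.
Hence the square classes in this sum are distinct. Moreover, the coefficient of
$\langle t_I\rangle$ in $c_{k'}$ is $c(I)+c(I')$, where $I'$ is the symmetric difference of
$I$ and $\{i,j\}$.

If $I$ contains exactly one of $i$ and $j$, then $\langle t_I\rangle$ does not occur on the
right of (\ref{eqn:fibre}). So $c(I)=c(I')$. As $i$ and $j$ are arbitrary, the function
$c(I)$ is invariant under all transpositions, and it depends only on $|I|$.

Now take $I=J\subset R$ with $|J|=2m$. Then (\ref{eqn:fibre}) gives
$c(J)+c(J\cup\{i,j\})=1$. But the complement of $J\cup\{i,j\}$ is $R-J$, which also has $2m$
elements. So $c(J\cup\{i,j\})=c(R-J)=c(J)$, a contradiction.
\end{proof}

\subsection{The affine counter-examples}
Corollary \ref{cor:criterion} and Propositions \ref{prop:Albert} and \ref{prop:generic}
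together prove the following.

\begin{theorem}[Failure of purity]
\label{thm:main}
Let $q$ be one of the following forms.
\begin{enumerate}
\item An anisotropic Albert form over a field $k$; in this case put $m=1$.
\item The form of rank $4m+2$ over $k=k_0(t_1,\dots,t_{4m+1})$ in
Proposition \ref{prop:generic}, for any $m\geq1$ and any field $k_0$.
\end{enumerate}
Let $X=\pp^{4m+1}_k-\{q=0\}$ and let $o\in X(k)$. Then there is a class in $W(X-o)$ whose
generic class does not come from $W(X)$. In particular, purity fails for the smooth affine
variety $X$ of dimension $4m+1$. \qed
\end{theorem}

By Lemma \ref{lem:support} (2), there is no counter-example of dimension $<5$.

\begin{corollary}
\label{cor:anyfield}
Let $k_0$ be any field of characteristic $\neq2$.
\begin{enumerate}
\item Purity fails for some smooth affine variety of dimension $8$ over $k_0$.
\item For every $m\geq1$ there are a smooth affine variety $Y$ over $k_0$, a closed subset
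$Z\subset Y$ of codimension $4m+1$, and a class in $W(Y-Z)$ whose generic class does not
come from $W(Y)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that $k$ in Theorem \ref{thm:main} is the function field of $\bA^r_{k_0}$. Over a
sufficiently small affine open subset $S\subset\bA^r_{k_0}$, the variety $X$ extends to the
smooth affine variety $Y=\pp^{4m+1}_S-\{q=0\}$, and $o$ extends to a section $Z\subset Y$.
After shrinking $S$, the class of the theorem extends to $Y-Z$. If its generic class came
from $W(Y)$, it would come from $W(X)$ by restriction. This proves (2).

For (1) we need an anisotropic Albert form over $k_0(x,y,z)$. Take
\[
q=\langle x,\ y,\ -xy,\ -(1+x),\ -z,\ (1+x)z\rangle,
\]
which has determinant $-1$. Its residue forms with respect to $z$ are
$\langle x,y,-xy,-(1+x)\rangle$ and $\langle-1,1+x\rangle$. The second is anisotropic
because $1+x$ is not a square in $k_0(x,y)$. Over $k_0((x))((y))$ the first becomes
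$\langle-1,x\rangle\perp y\langle1,-x\rangle$, which is anisotropic. So $q$ is anisotropic,
by Springer's theorem.
\end{proof}

\begin{example}
The form $\langle1,1,1,2,s,-2s\rangle$ over $\Q(s)$ has determinant $-1$. Its residue forms
$\langle1,1,1,2\rangle$ and $\langle1,-2\rangle$ are anisotropic over $\Q$. So it is an
anisotropic Albert form. The proof above therefore gives a counter-example of dimension $6$
over $\Q$.
\end{example}

\section{Projective varieties}
\label{sec:projective}

\subsection{From affine to projective counter-examples}
We pass to a finite cover which kills the ramification at infinity and which degenerates to
a split cover. The cover is the one in \cite[Theorem 17]{Kawamata}, with the branch divisor
chosen to depend on a parameter.

\begin{proposition}
\label{prop:cover}
Let $P$ be a smooth projective variety of dimension $d$ over an infinite field $k$. Let
$D=D_1+\dots+D_r$ be a strict normal crossings divisor on $P$ which supports an effective
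ample divisor. Assume that purity fails for $X_0=P-D$. Then purity fails for a smooth
projective variety $X$ of dimension $d$ over $K=k(t)$. If $k$ is algebraically closed, it
also fails for $X_{\bar K}$.
\end{proposition}

\begin{proof}
Let $\ffi\in W_{\nr}(X_0)$ be a class which does not come from $W(X_0)$. Choose an effective
divisor $A$ supported on $D$ such that all the line bundles $O(D_i+2A)$ are very ample. Let
$s_i$ and $a$ be the canonical sections of $O(D_i)$ and $O(A)$. By Bertini's theorem there are
sections $h_{ij}$ of $O(D_i+2A)$, $1\leq j\leq d$, whose zero divisors, together with $D$, form
a strict normal crossings divisor. Put
\[
g_{ij}=s_ia^2+th_{ij},\qquad u_{ij}=\frac{g_{ij}}{s_ia^2}=1+t\,\frac{h_{ij}}{s_ia^2}.
\]
Let $B_{ij}\subset P_K$ be the zero divisor of $g_{ij}$. The section $t^{-1}g_{ij}$ specializes
to $h_{ij}$ at $t=\infty$. Hence $\Delta=D+\sum B_{ij}$ has strict normal crossings on $P_K$.
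Let $X$ be the normalization of $P_K$ in the field obtained by adjoining square roots of all
the $u_{ij}$. We have
\[
\operatorname{div}(u_{ij})\equiv B_{ij}+D_i\mod2.
\]
These divisors are linearly independent modulo $2$, so $X$ is geometrically integral.

We check that $X$ is smooth. Consider the strict henselization of $P_K$ at a point $p$. All
its units are squares. If $p\in D_i$, then $p\notin B_{ij}$ for some $j$, because at most $d$
components of $\Delta$ pass through $p$. It follows that, modulo squares, the $u_{ij}$ generate
the same group as the local equations of the components of $\Delta$ through $p$. So, \'etale
locally, $X$ is a disjoint union of copies of the smooth scheme obtained by adjoining square
roots of these equations. This also shows that $X\to P_K$ has ramification index $2$ along
each $D_i$.

Next, the pull-back of $\ffi$ lies in $W_{\nr}(X)$. As $X\to P_K$ is finite, a point $x\in X$
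of codimension one lies over a point $y\in P_K$ of codimension one. If $y\notin D$, then
$\ffi$ comes from the local ring of $y$, and hence from that of $x$. If $y\in D$, then every
non-zero element of $K(P)$ has even valuation at $x$, so every form over $K(P)$ is unramified
at $x$. The same argument applies over $\bar K$.

It remains to show that $\ffi$ does not come from $W(X)$, nor from $W(X_{\bar K})$ when $k$ is
algebraically closed. A class in $W(X_{\bar K})$ with generic class $\ffi$ would be defined,
together with this equality, over a finite extension of $K$. So in both cases it suffices to
treat $X_{K'}$, where $K'$ is a finite extension of $K$ and the fraction field of a discrete
valuation ring $R$ which dominates $k[t]_{(t)}$ and has residue field $k$. Let $\pi$ be a
uniformizer of $R$.

The $u_{ij}$ are regular functions on $X_0\times\Spec R$, and they equal $1$ on the special
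fibre. Invert them and adjoin their square roots. The result is a smooth $R$-scheme $U$. Its
generic fibre $U_{K'}$ is open in $X_{K'}$, and its special fibre $U_k$ is a disjoint union of
copies of $X_0$. Choose one of these copies. By (L) and (D) we obtain a homomorphism
\[
W(U_{K'})\xrightarrow{\ \langle\pi\rangle\cdot\ }W(U_{K'})\longrightarrow
W^1_{U_k}(U)\cong W(U_k)\longrightarrow W(X_0).
\]
On generic classes it is, up to sign, the first residue map at the generic point of the
chosen copy. Write $\ffi=\langle a_1,\dots,a_e\rangle$ with $a_\nu\in k(X_0)^\times$. The
$a_\nu$ are units at that generic point, with residues $a_\nu$. So the first residue of $\ffi$
is $\ffi$ itself. Consequently, if $\ffi$ came from $W(X_{K'})$, and hence from $W(U_{K'})$,
then it would come from $W(X_0)$. This contradicts the choice of $\ffi$.
\end{proof}

\begin{theorem}[Failure of purity for projective varieties]
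\label{thm:projective}
\phantom{1}
\begin{enumerate}
\item If $k$ carries an anisotropic Albert form, then purity fails for a smooth projective
variety of dimension $5$ over $k(t)$.
\item Purity fails for a smooth projective variety of dimension $8$ over $\cc$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), note that $k$ is infinite. Apply Proposition \ref{prop:cover} to the Albert quadric
$D\subset\pp^5$, using Theorem \ref{thm:main}.

For (2), let $X_0$ be the affine variety of Corollary \ref{cor:anyfield} (1) over $\cc$. Embed
it as a closed subvariety of an affine space and take its projective closure. By Hironaka's
theorem, a sequence of blow-ups with centers at infinity produces a smooth projective variety
$P$ such that $D=P-X_0$ has strict normal crossings. The pull-back $H$ of the hyperplane at
infinity has support $D$. There is an effective exceptional divisor $G$ such that $-G$ is
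relatively ample. For large $e$, the divisor $eH-G$ is ample, effective and supported on $D$.
So Proposition \ref{prop:cover} gives a smooth projective counter-example of dimension $8$ over
the algebraic closure of $\cc(t)$. This field is isomorphic to $\cc$.
\end{proof}

\begin{example}
In case (1) one can take $A=0$. The variety $X$ is then the quotient of the intersection of six
quadrics
\[
y_0^2=q(x),\qquad y_j^2=q(x)+th_j(x)\quad(1\leq j\leq5)
\]
in $\pp^{11}$ by the free involution $(x,y)\mapsto(x,-y)$. Here $h_1,\dots,h_5$ are general
quadratic forms in the six variables $x$.
\end{example}

\subsection{Dependence on the model}

\begin{corollary}
\label{cor:birational}
There is a birational morphism $X'\to X$ of smooth projective varieties of dimension $5$ over
$\Q(s,t)$ such that $W(X)$ and $W(X')$ have different images in the Witt group of the function
field.
\end{corollary}

\begin{proof}
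Let $X$ be as in Theorem \ref{thm:projective} (1) with $k=\Q(s)$, and let $\ffi\in W_{\nr}(X)$
be a class which does not come from $W(X)$. By Lemma \ref{lem:support} (2), it comes from
$W(X-\Sigma)$ for a finite set $\Sigma$ of closed points. By Bertini's theorem, there is a
smooth subvariety of codimension $2$ containing $\Sigma$. Let $f:X'\to X$ be the blow-up
along it. Then $Z=f^{-1}(\Sigma)$ is a disjoint union of projective lines over the residue
fields of $\Sigma$, and their normal bundles have degree $-1$.

The duality on $D^b(\pp^1)$ with values in $O(-1)$ interchanges the generators $O$ and $O(-1)$,
and $H^*(\pp^1,O(-1))=0$. By (A), the groups $W^i(\pp^1,O(-1))$ vanish. Hence $W^1_Z(X')=0$, by
(D). So $W(X')\to W(X'-Z)$ is surjective, and $\ffi$ comes from $W(X')$.
\end{proof}

\end{document}
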